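\documentclass[pre,aps,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Exact level-spacing statistics of localized Instantaneous Normal Modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the level spacings of the Instantaneous Normal Modes of
three-dimensional soft spheres obey the Poisson law, in the thermodynamic
limit, in every spectral window away from zero where the modes are localized.
For $r^{-n}$ mixtures with $n>7$, including the usual $n=12$, the Poisson law
holds unconditionally beyond a finite threshold in both tails, at every
temperature and density. We also prove that level repulsion in a window forces
the fraction of localized modes in it to vanish.
\end{abstract}

\maketitle

\section{Introduction}

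Diagonalizing the Hessian of the potential energy at a thermal configuration
of a liquid gives its Instantaneous Normal Modes (INM). Theories that connect
the negative modes with diffusion need to know which of them are
localized~\cite{keyes,bela}. Following Sastry, Deo and Franz~\cite{deo},
Ciliberti and Grigera~\cite{cg} addressed this question through the level
spacings. For an $r^{-12}$ binary mixture with up to 2048 particles, they
found Poisson statistics below $\lambda_L=-16.8\pm1.4$ and Wigner-Dyson
statistics above, and inferred that $3.4\%$ of the negative modes are
localized. Finite-size scaling has since been used to locate the mobility
edges of INM~\cite{huang,clapa} and of saddle modes~\cite{coslovich}.

These results are numerical, and they presuppose the link between spacings and
localization. That localized states have Poisson statistics is a theorem for
the Anderson model and some of its
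relatives~\cite{molchanov,minami,gklopp}. The closest result to ours is that
of Dietlein and Elgart~\cite{de}, who treat disorder of rank higher than one,
with independent couplings of definite sign and exponential localization. The
Hessian of a liquid has correlated disorder of indefinite sign and power-law
couplings. Moreover, with disorder of higher rank the statistics of localized
levels can fail to be Poissonian because of degeneracies~\cite{hk}. This is a
real danger here, since the two negative modes of an isolated pair of
particles are exactly degenerate.

Here we establish the link for soft spheres in the canonical ensemble. The
spacing law is exactly $e^{-s}$ throughout any localized window not containing
zero (Theorem~\ref{poisson}). Level repulsion excludes any finite fraction of
localized modes (Theorem~\ref{repulsion}). For the interaction of
Ref.~\cite{cg}, the Poisson law holds beyond a finite threshold with no
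further hypothesis (Theorem~\ref{tails}). The key step is to show that the
degeneracies are always lifted (Theorem~\ref{simple}). We use neither a
low-density expansion nor any decay of correlations. We know of no earlier
proof of a spacing law for the INM of a three-dimensional liquid at finite
density.

\section{Theoretical background}

Consider $N$ particles of finitely many species, in any proportions, in a
periodic cube of side $L$ with $\rho=N/L^3$ fixed. A \emph{bond} is a pair of
particles together with a choice of periodic image. A bond with separation
$r_{ij}$ has energy $c_{ij}|r_{ij}|^{-n}$, where $n>3$ and $c_{ij}=c_{ji}>0$
depends only on the species. The total energy is $U$, and $\E$ is the average
with weight $e^{-\beta U}$, $0<\beta<\infty$. With $a=n+2$, the Hessian is
\begin{equation}
(u,H_Nu)=\sum_{\rm bonds}c_{ij}\,[u(i)-u(j)]\cdot K(r_{ij})[u(i)-u(j)],
\qquad K(r)=n|r|^{-a}\,(a\,\hat r\hat r^T-1).
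\label{hessian}
\end{equation}

Let $\lambda_1\le\dots\le\lambda_M$, $M=3N$, be its levels and $\psi_\alpha$
real orthonormal eigenvectors. The spacings of a sample are recorded by
\begin{equation}
\nu_N=\frac1M\sum_\alpha\delta_{(\lambda_\alpha,y_\alpha)},\qquad
y_\alpha=M(\lambda_{\alpha+1}-\lambda_\alpha),\quad y_M=\infty .
\end{equation}
This is a random probability measure on the compact space
$[-\infty,\infty]\times[0,\infty]$. Every sequence of sizes therefore has a
subsequence along which $\nu_N$ converges in law to some $\nu$. We allow $\nu$
to be random, so that phase coexistence is not excluded. The distribution
function $\zeta(\lambda)$ of its first marginal is the cumulative spectral
function, and $g=\zeta'$ is the density of states (DOS). The unfolded spacing
is $s=g(\lambda)y$, so the Poisson law $P(s)=e^{-s}$ reads
\begin{equation}
\nu(d\lambda,dy)=g(\lambda)\,d\lambda\;\,g(\lambda)e^{-g(\lambda)y}\,dy .
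\label{law}
\end{equation}

A family $\mathcal A_N$ of modes, which may depend on the sample, is called
\emph{localized} if
\begin{equation}
\lim_{R\to\infty}\limsup_{N\to\infty}\frac1N\,\E\sum_{\alpha\in\mathcal A_N}\;
\sum_{|x_i-x_j|>R}|\psi_\alpha(i)|^2|\psi_\alpha(j)|^2=0 ,
\label{loc}
\end{equation}
where distances are taken on the torus. This says only that the size of the
modes stays finite as $N\to\infty$, with $o(N)$ exceptions. No decay rate is
required. A window $I$ is called localized if the modes with
$\lambda_\alpha\in I$ form a localized family.

Below, $C$ denotes constants independent of $N$, $\#B$ is the number of
particles in a region $B$, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the trace and
Hilbert-Schmidt norms.

\section{Method}

We slightly dilate the neighborhood of one localized mode. This hardly changes
the statistical weight, but it drags one level across many others, which stay
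almost at rest. The spectrum seen from a level must then look like the
spectrum seen from an arbitrary nearby point. This is Mecke's characterization
of the Poisson process~\cite{mecke}. We now prepare the tools that make the
argument rigorous.

\emph{Equilibrium estimates.}
Let $W_i$ be the energy of the bonds at particle $i$, and
$w_i\le CW_i^{a/n}$ the sum of $|r|^{-a}$ over them. Fix all other particles,
and condition $x_i$ to lie in any given set of volume at least $L^3/2$. Its
density then obeys
\begin{equation}
p(x_i)\le CL^{-3}e^{-\beta W_i}.
\label{density}
\end{equation}
To see this, remove equal balls of total volume at most $L^3/8$, with radius
depending only on $\rho$, around the other particles. The integral of $W_i$
over the remainder is at most $CN$. Hence $W_i\le C$ outside a further volume
$L^3/8$, and the normalization is at least $L^3/C$. By (\ref{density}), all
moments of $W_i$ are bounded and the $k$-particle correlation functions are at
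most $C^k$. In particular $\E\,{\rm Tr}H_N^2\le CN$, so $\nu$ has no mass at
$\lambda=\pm\infty$.

Let $\Phi_t$ move all particles along a smooth vector field $X$ with
$|\nabla X|\le C$. For bounded $f$, integration by parts gives
\begin{equation}
\E f\circ\Phi_t-\E f=-\int_0^t\E[S\,f\circ\Phi_{t'}]\,dt',\qquad
|S|\le C\!\!\sum_{x_i\in{\rm supp}X}\!\!(1+W_i).
\label{flow}
\end{equation}
Here $S=\sum_i[{\rm div}X(x_i)-\beta X(x_i)\cdot\nabla_iU]$, and its bound
follows from $|X(x_i)-X(x_j)|\le C|r_{ij}|$. Equation~(\ref{flow}) also holds
conditionally on particles that the flow does not move.

\emph{The infinite system.}
Tag a particle uniformly at random and center the cube on it. Label the
particles by increasing distance, so that $x_1=0$. Counting particles in cubes
of side of order $R$ gives ${\rm Prob}(|x_j|>R)\le Cj/R^3$, and
(\ref{density}) gives $\E\sum_{|x_j|>R}|x_j|^{-n}\le CR^{3-n}$. By Skorokhod's
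theorem we may thus pass to a subsequence and couple the samples so that,
almost surely (a.s.), every position and species converges and
$(|x_j|^{-n})_{j\ge2}$ converges in $\ell^1$. Call the limit configuration
$\omega$, and let $H$ be its Hessian on $\ell^2(\mathbb N;\mathbb C^3)$. Then
$H_Nu\to Hu$ for every finitely supported $u$.

\begin{lemma}\label{infinite}
(a) Let $p\ge2$. An event has probability zero if, for every value of the
other variables, its section in $(x_2,\dots,x_p)$ has zero volume.

(b) A.s., $H$ is essentially self-adjoint on finitely supported vectors. Hence
$H_N\to H$ in the strong resolvent sense.

(c) A.s., every eigenspace of $H$ that does not vanish at particle 1 contains
a unit vector $u$ with $\sum_jw_j|u(j)|^2<\infty$.
\end{lemma}

\begin{proof}
(a) At finite $N$, sum over the identities of the $p-1$ nearest neighbors and
apply (\ref{density}) to each. Deleting $p-1$ random particles does not change
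the local limit. Therefore
\[
\E f\big(x_2,\dots,x_p;(x_j)_{j>p}\big)\le
C^p\int d\xi\;\E f\big(\xi;(x_j)_{j\ge2}\big)
\]
for bounded continuous $f\ge0$ with compact support in $\xi$. The inequality
extends to all Borel $f\ge0$, which proves (a).

(b) By (\ref{density}), $\E\sum_{|x_j|<R}W_j^8\le CR^3$. The Borel-Cantelli
lemma gives $\max_{|x_j|<R}W_j=O(R^{1/2})$. Let $\chi_R=\chi(|x|/R)$, where
$0\le\chi\le1$ is smooth, equals 1 on $[0,1]$ and vanishes beyond 2. The
absolute row sums of $[H,\chi_R]$ are at most
$CW_i^{(n+1)/n}/R=O(R^{-1/3})$ for $|x_i|<4R$, and at most $C(1+W_1)R^{-2}$
otherwise. Thus $\|[H,\chi_R]\|\to0$. If $H^*u=\pm iu$, then
$\|\chi_Ru\|^2\le\|[H,\chi_R]\|\,\|u\|^2\to0$, so $u=0$.

(c) Averaging over the tag gives
$\E\sum_jw_j\|(e^{i\tau H_N})_{j1}\|_2^2=3\E w_1\le C$ for all real $\tau$. By
(b) and Fatou's lemma the bound holds for $H$. Averaging over $\tau$ (Wiener's
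theorem) yields $\E\sum_\mu\sum_jw_j\|(\Pi_\mu)_{j1}\|_2^2\le C$, where
$\Pi_\mu$ are the eigenprojections of $H$. Take for $u$ a normalized nonzero
column of $\Pi_\mu$ belonging to particle 1.
\end{proof}

\emph{Local dilations.}
Take $X=\pm x\chi_R(x)$, with the upper sign when studying negative levels and
the lower sign for positive ones. By (\ref{density}) and (\ref{flow}), the law
of the tagged configuration changes little in total variation:
\begin{equation}
|\E f\circ\Phi_t-\E f|\le CR^3\,t\,\sup|f| .
\label{tv}
\end{equation}
Let $H_N(t)$ be the Hessian after the flow. Only finitely many particles move,
and each bond contributes at most $C|r|^{-a}$ to $\|dH_N/dt\|_1$. Hence
$dH_N/dt$ converges in trace norm, as $N\to\infty$ and $t\to0$, to
$H_R'=\sum_kX(x_k)\cdot\nabla_kH$. Let $u$ be as in Lemma~\ref{infinite}(c),
with eigenvalue $\mu$. Since $K$ is homogeneous of degree $-a$, dominated
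convergence in the sum over bonds gives the velocity of this level:
\begin{equation}
v_R(u)\equiv(u,H_R'u)\longrightarrow a|\mu|\qquad(R\to\infty).
\label{euler}
\end{equation}

\section{Results}

\subsection{A case study: finite clusters}

We begin with $q$ particles in open space, and discard the three translations.

\begin{lemma}\label{cluster}
For $q\ge3$ and any species, the $3q-3$ remaining levels are distinct on a
dense set of configurations.
\end{lemma}

\begin{proof}
The discriminant is real-analytic on the connected space of configurations, so
one example suffices. We construct by induction an example whose levels are
distinct and nonzero.

Add a particle at a distant point $y$ to a cluster whose levels are nonzero.
Let $c_j$ be its couplings, and choose the origin so that $\sum_jc_jx_j=0$.
Three small levels appear. Up to $O(|y|^{-2a})$ they are the eigenvalues of
$(1+1/q)\sum_jc_jK(y-x_j)$. The leading term, proportional to $K(y)$, has a
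simple longitudinal eigenvalue and a double transverse one, both nonzero. The
next term, restricted to the transverse plane, is
$(1+1/q)\,na|y|^{-a-2}\Theta$ plus a multiple of the identity, where
$\Theta=\sum_jc_jx_jx_j^T$. The new levels are therefore distinct for large
$|y|$, provided that $\Theta$ is not scalar on that plane.

For $q=2$, take $y$ perpendicular to the pair, which meets this condition. The
doublet of the pair is split as well, because the first-order perturbation on
it is, to leading order, $\frac12(c_1+c_2)K(y)$ restricted to a plane
containing $y$. For $q\ge3$, stretch the cluster slightly if necessary so that
$\Theta$ is not scalar, and choose the direction of $y$ accordingly.
\end{proof}

\subsection{The INM spectrum: absence of degeneracies}

The levels of the infinite system are not isolated, so Lemma~\ref{cluster}
cannot be transferred by perturbation theory. We go instead to complex values
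of the spectral parameter, where distant particles can be removed. Naboko,
Nichols and Stolz~\cite{nns} used complex energies in a similar way for
Anderson-type models, and local discriminants appear in Ref.~\cite{de}.

\begin{theorem}\label{simple}
A.s., every nonzero eigenvalue of $H$ whose eigenspace does not vanish at
particle 1 is simple.
\end{theorem}

\begin{proof}
Fix $k\ge2$ and a coordinate direction $e$. Let $H+V(t)$ be the Hessian with
$x_k$ replaced by $x_k+te$. Then $V(t)$ is analytic in trace norm on the
complex disc $\mathbb D$ around $0$ whose radius is one quarter of the
distance from $x_k$ to its nearest neighbor. For ${\rm Im}\,z>0$ define the
regularized determinant~\cite{simon}
\[
D(t,z)={\det}_2\big[1+G(z)V(t)\big],\qquad G(z)=(H-z)^{-1}.
\]
Note that $D(0,z)=1$. For a circle $\gamma\subset\mathbb D$ on which $D\ne0$,
let $\Delta=\prod_{i<j}(t_i-t_j)^2$, where $t_i$ are the zeros of $D(\cdot,z)$
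inside $\gamma$. This is a polynomial in the integrals
$\oint_\gamma t^m\partial_t\log D\,dt$. It is thus holomorphic in $z$, and
real-analytic in any finite set of positions.

\emph{Step 1: for fixed $z$, the zeros of $D(\cdot,z)$ are a.s.\ simple.}
Otherwise, for some circle $\gamma$ with rational center and radius,
$\Delta=0$ with positive probability. The zeros of a real-analytic function
near which it does not vanish identically form a null set. By
Lemma~\ref{infinite}(a) we can therefore choose $\omega$ such that, for every
$p$, $\Delta$ vanishes in a neighborhood of $(x_2,\dots,x_p)$. We can also
require that the $x_j$, $j\ge2$, have distinct lengths and directions.

Let $(x_2,\dots,x_q)$, $q\ge\max(k,3)$, vary in a small ball $O$. Replace also
finitely many $x_j$ with $j>q$ by $b_jx_j$, $b_j\ge1$. No particles collide if
$O$ is small. Along any sequence of such configurations with $q\to\infty$ and
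$O$ shrinking, the Hessians converge to $H$ on finitely supported vectors. So
$G(z)$ converges strongly, while $V(t)$ converges in trace norm, uniformly on
$\gamma$. Hence we can fix $q$ and $O$ such that $|D|$ is bounded below on
$\gamma$ for \emph{all} these configurations. By analytic continuation in the
positions and the $b_j$, $\Delta=0$ for all of them.

Now take $b_j=p$ for $q<j\le p$ and let $p\to\infty$. On vectors supported on
the first $q$ particles, the Hessian and its resolvent converge to those of
the isolated cluster, and $V(t)$ converges in trace norm to that of the
cluster. Let $\mathcal P(t,z)$ be the characteristic polynomial of the cluster
with $x_k$ displaced by $te$, translations excluded. We conclude that
$\mathcal P(\cdot,z)$ has a multiple zero inside $\gamma$ for every
configuration in $O$.

Fix one of these configurations and apply the conclusion to its dilations by
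factors $b$ close to 1. By homogeneity, $\mathcal P(\cdot,b^az)$ has a
multiple zero in $\mathbb D$ for all such $b$. The analytic set
$\{\mathcal P=\partial_t\mathcal P=0\}$ thus contains a complex curve on which
the second variable is not constant. Differentiating $\mathcal P=0$ along it
gives $\partial_z\mathcal P=0$ there. The variable $t$ is not constant on the
curve either, because each $t$ gives finitely many roots. So the discriminant
of $\mathcal P(t,\cdot)$ vanishes on an open set of $t$, and hence at $t=0$.
Every configuration in $O$ then has a multiple level, contradicting
Lemma~\ref{cluster}.

\emph{Step 2: return to the real axis.}
Let $\mathcal D$ be the event that $H$ has a multiple eigenvalue with a real
unit eigenvector $u$ such that $(u,V'(0)u)\ne0$. By Lemma~\ref{infinite}(c)
and (\ref{euler}), it suffices to show that $\mathcal D$ is null for each $k$
and $e$. Suppose it is not. By Lemma~\ref{infinite}(a) and Fubini's theorem,
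there is an $\omega$ whose displaced configurations lie in $\mathcal D$ for a
set of real $t\in\mathbb D$ of positive length. We may assume that the
conclusion of Step 1 holds for this $\omega$ at a dense set of $z$.

Choose corresponding eigenpairs $(\mu_t,u_t)$. They satisfy
\begin{equation}
(\mu_t-\mu_{t'})\,(u_t,u_{t'})=\big(u_t,[V(t)-V(t')]u_{t'}\big).
\label{twotimes}
\end{equation}
So each $(t_0,u_{t_0})$ has a neighborhood in $\mathbb R\times\ell^2$ in which
$|t-t'|\le{\rm const}\,|\mu_t-\mu_{t'}|$. Countably many of these
neighborhoods cover all the pairs $(t,u_t)$. The values $\mu_t$ therefore form
a set of positive outer measure.

Let $A$ be multiplication by $(1+|x_j|)^{-a/2}$. It is Hilbert-Schmidt, and
$V=A\tilde VA$ with $\tilde V(t)$ bounded and analytic. Hence
$D=\det_2[1+\Gamma(z)\tilde V(t)]$ with $\Gamma=AGA$. A trace-class analytic
function on the upper half-plane with nonnegative imaginary part has
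nontangential limits in Hilbert-Schmidt norm at almost every real
point~\cite{naboko}. This defines $\Gamma(E)$ and $D(t,E)$ for almost every
$E$. If $[H+V(t)]u=Eu$, then
\[
[1+\Gamma(z)\tilde V(t)]Au=(E-z)AG(z)u .
\]
When $E$ is not an eigenvalue of $H$, the right side vanishes as $z\to E$
vertically. Since $A$ is injective, a multiple eigenvalue $E=\mu_t$ gives
$1+\Gamma(E)\tilde V(t)$ a kernel of dimension at least two. Thus $D(\cdot,E)$
has a multiple zero for a set of $E$ of positive measure.

By countability there are a circle $\gamma$, a height $h>0$ and a compact
subset $\mathcal F$ of this set, of positive measure and diameter less than
$h$, with two properties. The circle encloses a multiple zero for each
$E\in\mathcal F$, and $|D|$ is bounded below on $\gamma$ for all $z$ in
\[
\{E+i\eta:\ {\rm dist}(E,\mathcal F)<\eta<h\}.
\]
This is a Jordan domain with rectifiable boundary. On it $\Delta(z)$ is
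bounded and holomorphic, with boundary values zero on $\mathcal F$. By the
Riesz-Privalov theorem~\cite{duren}, such a function cannot have zero boundary
values on a set of positive length unless it vanishes identically. This
contradicts Step 1.
\end{proof}

We can now identify the localized modes of a large sample. Let $u_1,u_2,\dots$
be the unit eigenvectors of $H$ that have nonzero eigenvalues $\mu_i$ and
nonzero \emph{weights} $m_i=|u_i(1)|^2$, so that $\sum_im_i\le3$. The weight
of a mode of $H_N$ is likewise $|\psi_\alpha(1)|^2$. The mode is an
\emph{$\varepsilon$-copy} of $u_i$ if
$\min_\pm\|\psi_\alpha\pm u_i\|+|\lambda_\alpha-\mu_i|\le\varepsilon$. We take
$\varepsilon<1/2$, so that each $u_i$ has at most one copy.

\begin{lemma}\label{copies}
Let $\mathcal A_N$ be localized and $J\not\ni0$ compact. Consider the modes of
$\mathcal A_N$ with levels in $J$ that are not $\varepsilon$-copies of
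$u_1,\dots,u_j$. Their expected total weight is at most
$\E\sum_{i>j}m_i+o(1)$. Moreover, if an open window $I\not\ni0$ is localized,
then for each $i$ the probability that $\mu_i\in I$ and $u_i$ has no
$\varepsilon$-copy tends to zero.
\end{lemma}

\begin{proof}
Let $P_q$ project on the first $q$ particles. By (\ref{loc}) and Markov's
inequality, the modes of $\mathcal A_N$ with
$\|P_q\psi_\alpha\|^2<1-\varepsilon^2/4$ have expected weight tending to zero
as $N\to\infty$ and then $q\to\infty$. There are at most $6q$ other modes.
Those among them with $|\psi_\alpha(1)|<1/q$ weigh at most $6/q$ in total.

Any weak limit of the remaining modes is an eigenvector of $H$, by
Lemma~\ref{infinite}(b). By Theorem~\ref{simple} it equals $bu_i$, with
$1-\varepsilon^2/4\le b^2\le1$ and with $i$ in the finite set
$\{m_i\ge q^{-2}\}$. For large $N$ these modes are thus $\varepsilon$-copies
of distinct $u_i$, with weights at most $m_i+o(1)$. This proves the first
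claim.

For the second, take a continuous $0\le f\le1$ with compact support in $I$.
Spectral measures converge, so
$\lim\E\sum_\alpha f(\lambda_\alpha)|\psi_\alpha(1)|^2\ge\E\sum_if(\mu_i)m_i$.
Comparison with the first claim gives
\[
\limsup_N\E\sum_{i\le j}f(\mu_i)m_i\,\one(u_i\text{ has no
$\varepsilon$-copy})\le\E\sum_{i>j}m_i+j\,o_\varepsilon(1).
\]
The left side can only grow as $\varepsilon\to0$ and then $j\to\infty$, while
the right side tends to zero.
\end{proof}

\subsection{The INM spectrum: Poisson statistics}

\begin{theorem}\label{poisson}
Let $n>3$, and let $I\not\ni0$ be a localized open interval. For every limit
$\nu$, a.s.\ $\zeta$ is absolutely continuous on $I$ and (\ref{law}) holds on
$I\times[0,\infty]$. In particular, suppose that the cumulative spectral
function has a nonrandom limit $\zeta$, and put
$s_\alpha=M[\zeta(\lambda_{\alpha+1})-\zeta(\lambda_\alpha)]$. Then for every
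closed interval or half-line $J\subset I$ and every $s>0$,
\[
\frac1M\#\{\alpha:\lambda_\alpha\in J,\ s_\alpha>s\}\longrightarrow
e^{-s}\int_Jg(\lambda)\,d\lambda\qquad\text{in probability.}
\]
\end{theorem}

\begin{proof}
Let $h_x(E)$ be 1 if $H_N$ has no level in $(E,E+x/M]$, and 0 otherwise. For
continuous $f$ with compact support in $I$, define
\[
\mathcal E_N(\delta,x)=\int f(\lambda)\Big[\one(y>x)-\frac1{a|\lambda|\delta}
\int_\lambda^{\lambda+a|\lambda|\delta}h_x(E)\,dE\Big]d\nu_N .
\]
We first show that, for every continuous functional $F$ and every $x_0$,
\begin{equation}
\lim_{\delta\to0}\limsup_{N\to\infty}\sup_{0<x\le x_0}
\big|\E\,F(\nu_N)\,\mathcal E_N(\delta,x)\big|=0 .
\label{mecke}
\end{equation}
It suffices to treat sequences with $\delta\to0$, $N\delta\to\infty$ and
$x\le x_0$, and we may pass to subsequences.

\emph{Step 1: motion of one level.}
Fix $R$, and apply the local dilation for a time $t$ uniform in $[0,\delta]$.
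The new configuration converges to the same $\omega$, and by (\ref{tv}) the
window $I$ is still localized. So Lemma~\ref{copies} applies before and after
the dilation. Along a subsequence, and for suitable $\varepsilon_N\to0$, the
following then holds a.s.\ for each $u=u_i$ with $\mu_i\in I$. The set
$\mathcal G$ of times at which $H_N(t)$ has an $\varepsilon_N$-copy of $u$
contains 0 for large $N$ and has length $[1-o(1)]\delta$. Call this copy the
\emph{tracked} mode, and its level $\lambda^t$. Assume that $v=v_R(u)>0$.

The identity (\ref{twotimes}), applied to two tracked modes, gives
\begin{equation}
\lambda^t-\lambda^{t'}=[v+o(1)](t-t')\qquad\text{uniformly for }
t,t'\in\mathcal G .
\label{linear}
\end{equation}
Hence, for $t$ uniform in $\mathcal G$, the law of $\lambda^t$ is within
$o(1)$ in total variation of the uniform law on
$[\lambda^0,\lambda^0+v\delta]$.

Next we show that the other levels hardly move. Let $\Pi_t$ project on the
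untracked modes with levels in $J_N=[\lambda^0,\lambda^0+2v\delta]$. This
interval shrinks to the simple eigenvalue $\mu_i$. By strong resolvent
convergence, the spectral weight of a fixed vector $u'$ in $J_N$ is at most
$|(u,u')|^2+o(1)$, and the tracked mode already carries this much. Thus
$\Pi_t\to0$ strongly, uniformly for $t\in\mathcal G$. Since $dH_N/dt$
converges in trace norm, $\|\Pi_t(dH_N/dt)\Pi_t\|_1$ is $o(1)$ on $\mathcal G$
and bounded elsewhere. Let $\mathcal B$ be the set of points of $J_N$ occupied
at some time by a level that is untracked at that time. The levels are
Lipschitz in $t$, so the Hellmann-Feynman formula gives
\[
|\mathcal B|\le\int_0^\delta\|\Pi_t(dH_N/dt)\Pi_t\|_1\,dt=o(\delta).
\]

For all but a fraction $o(1)$ of the times $t\in\mathcal G$, both
$E=\lambda^t$ and $E'=E+x/M$ therefore lie in $J_N\setminus\mathcal B$. Take
such a $t>0$, and let $\alpha$ be the tracked index. By (\ref{linear}), no
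level meets $E$ before time $t$, and none meets $E'$ up to time $t$. At time
$t$ only $\lambda_\alpha$ equals $E$, and it arrives from below because its
velocity is $v+o(1)$. So $\lambda_{\alpha+1}(0)$ is the first level of
$H_N(0)$ above $E$, and it lies on the same side of $E'$ as
$\lambda_{\alpha+1}(t)$. This means that
$\one(y_\alpha(t)>x)=h_x(\lambda^t)$, with $h_x$ computed at time zero.
Consequently,
\begin{equation}
\frac1\delta\int_{\mathcal G}\one(y_{\rm tracked}(t)>x)\,dt=
\frac1{v\delta}\int_{\lambda^0}^{\lambda^0+v\delta}h_x(E)\,dE+o(1).
\label{sweep}
\end{equation}

\emph{Step 2: sum over levels.}
The tag is uniform, so inside the expectation in (\ref{mecke}) we may replace
$M^{-1}\sum_\alpha$ by $\frac13\sum_\alpha|\psi_\alpha(1)|^2$. By (\ref{tv})
we may evaluate the term containing $\one(y>x)$ at the random time $t$. The
factor $F(\nu_N)$ changes by $o(1)$, because Lidskii's inequality gives
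\[
\frac1M\sum_{\alpha<M}|y_\alpha(t)-y_\alpha(0)|\le
2\sum_\alpha|\lambda_\alpha(t)-\lambda_\alpha(0)|\le
2\|H_N(t)-H_N(0)\|_1\to0 .
\]
By Lemma~\ref{copies}, both terms of $\mathcal E_N$ may be restricted to the
copies of $u_1,\dots,u_j$, with an error that vanishes as $j\to\infty$.
Applying (\ref{sweep}) to each copy, and the trivial bound when $v_R\le0$, we
obtain
\[
\limsup_N|\E\,F\,\mathcal E_N|\le C\,\E\sum_im_i|f(\mu_i)|
\min\Big(1,\Big|\frac{v_R(u_i)}{a|\mu_i|}-1\Big|\Big).
\]
By (\ref{euler}) this vanishes as $R\to\infty$, which proves (\ref{mecke}).

\emph{Step 3: the spacing law.}
A gap of length $y/M$ contains a length $\min(x,y)/M$ on which $h_x=0$. So
when $\nu_N\to\nu$, the function $h_x$ converges weakly to a function
$0\le\bar h_x\le1$ given by
\begin{equation}
[1-\bar h_x(\lambda)]\,d\lambda=\int_y\min(x,y)\,\nu(d\lambda,dy).
\label{holes}
\end{equation}
Also $\int(1-h_x)\,dE\le x$. With $F=1$ and $f\ge0$, (\ref{mecke}) thus gives
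$\E\int f\,\one(y<x)\,d\nu\le Cx/\delta+o_\delta(1)$. Letting $x\to0$ and then
$\delta\to0$ shows that $\nu(I\times\{0\})=0$. By (\ref{holes}), $\zeta$ is
then absolutely continuous on $I$.

Let $Q_\lambda(x)$ be the probability under $\nu$ that $y>x$, given $\lambda$.
For $x$ outside a countable set we can take the limits in (\ref{mecke}), using
Lebesgue's differentiation theorem as $\delta\to0$. This gives
\[
\E\,F(\nu)\int f(\lambda)\,[Q_\lambda(x)-\bar h_x(\lambda)]\,g(\lambda)\,
d\lambda=0 .
\]
Since $F$ and $f$ are arbitrary, (\ref{holes}) yields, a.s.\ and for almost
every $\lambda\in I$ with $g(\lambda)>0$,
\[
Q_\lambda(x)=1-g(\lambda)\int_0^xQ_\lambda(x')\,dx' .
\]
This holds for a dense set of $x$, and hence for all $x$ by monotonicity. Its
solution is $Q_\lambda(x)=e^{-g(\lambda)x}$, which is (\ref{law}).

For the last assertion, unfold first with a continuous, compactly supported
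$\tilde g$ in place of $g$. The spacings are then
$\tilde g(\lambda_\alpha)y_\alpha+o(1)$ for bounded $y_\alpha$, and
(\ref{law}) applies. Apart from the last level in $J$, the replacement changes
the $s_\alpha$ by a total of at most $M\int_J|g-\tilde g|$. Let
$\tilde g\to g$ in $L^1(J)$.
\end{proof}

\subsection{The INM spectrum: level repulsion}

To count localized modes from spacing data, one must also exclude that they
hide inside a window with Wigner-Dyson statistics.

\begin{theorem}\label{repulsion}
Let $n>3$, and let $J\not\ni0$ be a compact interval. Suppose that
$\E\nu_N\to\bar\nu$, with $\bar\nu(J\times\{\infty\})=0$ and
$\bar\nu(J\times[0,x])=o(x)$ as $x\to0$. Then every localized family has on
average only $o(N)$ levels in $J$.
\end{theorem}

The hypothesis holds, for example, if the DOS is bounded on $J$ and the
spacing law is that of Wigner and Dyson.

\begin{proof}
Fix $R$ and $\tau>0$, and dilate for a time $t=\tau/M$. Let $\psi_\alpha$ be
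an $\varepsilon_N$-copy of $u=u_i$, with $\varepsilon_N\to0$ slowly and
$v=v_R(u)>0$. Let $\Pi$ project on the levels within $N^{-1/2}$ of
$\lambda_\alpha$. As in Step 1 above, $\Pi\to uu^T$ strongly. So, in norm,
\[
\Pi[H_N(t)-H_N]\Pi=vt\,\psi_\alpha\psi_\alpha^T+o(1/N).
\]
For spectral parameters within $O(1/N)$ of $\lambda_\alpha$, eliminating the
range of $1-\Pi$ by a Schur complement adds only $O(t^2N^{1/2})=o(1/N)$. In
that range, up to $o(1/N)$, the level $\lambda_\alpha$ moves by $vt$ and the
others stay fixed. If $y_\alpha-v\tau$ stays in a compact subset of
$(0,\infty)$, the moved level is separated from both neighbors by at least a
constant times $1/N$. Its eigenvector is then $\pm\psi_\alpha+o(1)$, and its
spacing is $y_\alpha-v\tau+o(1)$.

Let $\bar\nu_{\mathcal A}\le\bar\nu$ be a limit of the part of $\E\nu_N$ that
comes from a localized family. Let $f\ge0$ be continuous, with compact support
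in the open quadrant containing $J\times(0,\infty)$. We evaluate
$\E\int f\,d\nu_N$ at time $t$, using (\ref{tv}), and keep only the modes just
described. Lemma~\ref{copies}, followed by (\ref{euler}) as $R\to\infty$,
gives
\[
\int f(\lambda,y)\,d\bar\nu\ge
\int f(\lambda,y-a|\lambda|\tau)\,d\bar\nu_{\mathcal A}.
\]
So every strip $\{\lambda\in J,\ 0<y-a|\lambda|\tau\le x\}$, $\tau\ge0$, has
$\bar\nu_{\mathcal A}$-mass at most $\bar\nu(J\times[0,x])=o(x)$. For fixed
$y_0$, $O(1/x)$ such strips cover $J\times(0,y_0]$, whose mass is therefore
zero. By hypothesis there is no mass at $y=0$ or $y=\infty$ either.
\end{proof}

\subsection{The INM spectrum: the tails}

\begin{theorem}\label{tails}
Let $n>7$. At every temperature and density there is a finite $\Lambda$ such
that the conclusions of Theorem~\ref{poisson} hold on $(-\infty,-\Lambda)$ and
on $(\Lambda,\infty)$. Every half-line contains on average a fraction of the
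levels that stays positive as $N\to\infty$.
\end{theorem}

\begin{proof}
We verify (\ref{loc}) by adapting the multiscale method~\cite{fs,dk}, with
geometrically growing scales as in Ref.~\cite{gklein}. Put $\theta=n-1$ and
$\kappa=\min[1,(n-7)/4]$. To a length $\ell$ we associate the width
$\eta=\ell^{3\kappa-\theta}$, so that $\ell^6\eta\le\ell^{-\kappa}$.

For a ball $B$ of radius $\ell\le L/100$, let $B^-$ and $B^+$ be the
concentric balls of radii $\ell/4$ and $2\ell$. Let $\chi_B$ be the indicator
of the concentric ball of radius $3\ell/4$. Two balls are \emph{separated} if
their $B^+$ are disjoint. Let $H_B$ be the sum in (\ref{hessian}) over the
bonds lying in $B$. Let $T_B$ keep only those of length at most $\ell/Y$, with
$Y>8$ fixed below, and put $G_B=(T_B-z)^{-1}$. For any operator $\tilde H$,
\begin{equation}
\one_{B^-}=\one_{B^-}G_B\big\{\chi_B(\tilde H-z)-\chi_B(\tilde H-T_B)
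+[T_B,\chi_B]\big\}.
\label{geometric}
\end{equation}

In place of independence we use conditional estimates. All probabilities
concerning $B$ are bounded uniformly given the particles in any region
$\Omega$ disjoint from $B^+$ with $|\Omega\cup B^+|\le L^3/2$. Equations
(\ref{density}) and (\ref{flow}) hold under such conditioning.

\emph{Step 1: a Wegner estimate.}
For $|E|\ge2$, $0<t\le1$ and $\ell\ge1$, we claim that
\begin{equation}
\E\,\#\{\text{levels of $H_B$ in }[E-t,E+t]\}\le C\ell^6t .
\label{wegner}
\end{equation}
Take an outward radial flow that is a pure dilation on $B$ and vanishes
outside $B^+$. Let $\mathcal N$ count the levels of $H_B$ with modulus at
least $|E|-t$. If the shell between radii $e^{-t}\ell$ and $\ell$ is empty,
then $H_B\circ\Phi_t=e^{-at}H_B$. The count in (\ref{wegner}) is therefore
always at most
$\mathcal N-\mathcal N\circ\Phi_t+6\,\#B\,\#({\rm shell})$. Since
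$\mathcal N\circ\Phi_{t'}\le3\#B^+$, the claim follows from (\ref{flow}) and
(\ref{density}).

\emph{Step 2: induction on scales.}
Call $B$ \emph{resonant} at $z$ if ${\rm dist}(z,{\rm spec}\,T_B)<\eta$. Call
it \emph{regular} if
$\|\one_{B^-}G_B[T_B,\chi_B]\|\le\ell^{-2\theta}$ for every nonresonant $z$
with $|{\rm Re}\,z|\ge\Lambda_0$, where $\Lambda_0\ge3$. Let $p_k$ be the
supremum of the conditional probabilities that a ball of radius
$\ell_k=Y^k\ell_0$ is not regular. We show that $p_k\le\ell_k^{-\kappa/2}$ for
suitable $Y$, $\ell_0$ and $\Lambda_0$.

Let $\ell=\ell_k$, and let $\hat B$ have radius $Y\ell$. Its \emph{sub-balls}
have radius $\ell$ and centers on a grid of spacing $\ell/4$, within $Y\ell/2$
of the center of $\hat B$. Fix an integer $q\ge2+3/\kappa$ and consider three
conditions:
\begin{itemize}
\item[(i)] $\#\hat B\le\ell^{3+\kappa}$, and no two particles of $\hat B$ are
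closer than $\ell^{-2}$;
\item[(ii)] no two separated sub-balls are both irregular;
\item[(iii)] no $q$ mutually separated sub-balls are resonant at a common $z$
with $|{\rm Re}\,z|\ge\Lambda_0$.
\end{itemize}
Condition (i) fails with probability at most $C\ell^{-\kappa}$, and (ii) with
probability at most $Cp_k^2$. Here $C$ may depend on $Y$, but not on $\ell_0$
or $\Lambda_0$. Under (i), for each sub-ball $B$,
\[
\|T_{\hat B}\|\le C\ell^{4+2a},\qquad
\|H_B-T_B\|+\|\chi_B(T_{\hat B}-T_B)\|\le C\ell^{\kappa-\theta}\le\eta .
\]
If (i) holds and (iii) fails, then $q-1$ separated balls each have a level of
$H_B$ within $4\eta$ of one level of a further ball. Conditioning successively
and using (\ref{wegner}) bounds this probability by
$C\ell^3(\ell^6\eta)^{q-1}\le C\ell^{-\kappa}$.

We now show that (i)--(iii) make $\hat B$ regular. Fix $z$ nonresonant for
$\hat B$, with $|{\rm Re}\,z|\ge\Lambda_0$. Let
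$u=G_{\hat B}[T_{\hat B},\chi_{\hat B}]u'$ with $\|u'\|=1$. Then
$(T_{\hat B}-z)u=0$ on every sub-ball. If $B$ is regular and nonresonant,
(\ref{geometric}) with $\tilde H=T_{\hat B}$ gives
\begin{equation}
\|\one_{B^-}u\|\le C\ell^{-2\kappa}\|\one_{B^+}u\| .
\label{decay}
\end{equation}
By (ii) and (iii), the centers of all other sub-balls lie within $4\ell$ of at
most $q$ points. Fix an integer $b$ with $\kappa b>4\theta+4a+8$, and choose
$Y/4>8q+(q+1)(6b+4)$. Between radii $Y\ell/4$ and $Y\ell/2$ there is then a
shell of width $(6b+4)\ell$ free of such centers. Let $r_*$ be its middle
radius, and $S_j$ the shell of radii $r_*\pm(3j+1)\ell$. Covering $S_j$ by
balls $B^-$, (\ref{decay}) gives
$\|\one_{S_j}u\|\le\ell^{-\kappa}\|\one_{S_{j+1}}u\|$ for $j<b$ and large
$\ell_0$.

Let $\chi_*$ be the indicator of the ball of radius $r_*$. Then
$\chi_*u=G_{\hat B}[T_{\hat B},\chi_*]u$, and the commutator involves only the
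values of $u$ on $S_0$. Hence
\[
\|\one_{\hat B^-}u\|\le\big(2\|G_{\hat B}\|\,\|T_{\hat B}\|\big)^2
\ell^{-\kappa b}\le C\ell^{2\theta+8+4a-\kappa b}\le(Y\ell)^{-2\theta},
\]
and $\hat B$ is regular.

We have shown that $p_{k+1}\le C(p_k^2+\ell_k^{-\kappa})$. This propagates the
desired bound once $\ell_0$ is large. At scale $\ell_0$, the bound
$\|T_B\|\le C\ell_0^{4+2a}$ fails with probability at most
$C\ell_0^{-\kappa}$. When it holds, $B$ is regular provided that $\Lambda_0$
is large enough. This starts the induction.

\emph{Step 3: verification of (\ref{loc}).}
Put $\Lambda=\Lambda_0+1$. For separated balls $B,B'$ of radius $\ell=\ell_k$,
let
\[
\Sigma=\sum_{|\lambda_\alpha|>\Lambda}\|\one_{B^-}\psi_\alpha\|^2\,
\|\one_{B'^-}\psi_\alpha\|^2\le3\#B .
\]
Let $Z_B=\sum_j(\ell+|x_j-x|)^{-a}$, where $x$ is the center of $B$ and the
sum includes periodic images. Summing rows and columns gives
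$\|\chi_B(H_N-T_B)\|+\|H_B-T_B\|\le CZ_B$. Also $\E Z_B\le C\ell^{-\theta}$.
Outside an event of probability $C\ell^{-\kappa/2}$, both balls are thus
regular and $Z_B,Z_{B'}\le\ell^{\kappa-\theta}$. By the Cauchy-Schwarz
inequality, the exceptional event contributes at most $C\ell^{3-\kappa/4}$ to
$\E\Sigma$. We work outside it.

If $B'$ is nonresonant at $\lambda_\alpha$, then (\ref{geometric}) with
$\tilde H=H_N$ gives $\|\one_{B'^-}\psi_\alpha\|\le C\ell^{-2\kappa}$. These
modes contribute at most $C\ell^{3-4\kappa}$ to $\E\Sigma$. Each remaining
level is within $\eta$ of a level $\mu$ of $T_{B'}$ with $|\mu|\ge\Lambda_0$.
Let $\Pi$ be the spectral projection of $H_N$ on $[\mu-\eta,\mu+\eta]$.
Multiply (\ref{geometric}) for $B$, at the nonresonant point $z=\mu+i\eta$, by
$\Pi$. Using $\|H_B-T_B\|\le\eta$, we obtain
\[
\|\one_{B^-}\Pi\|_2^2\le C\sum_{\mu'\in{\rm spec}\,H_B}
\frac{\eta^2}{(\mu'-\mu)^2+\eta^2}+C\ell^{-4\theta}\#B .
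\]
Given the particles in $B'$, the right side has mean at most
$C\ell^6\eta\le C\ell^{-\kappa}$, by (\ref{wegner}). There are at most $3\#B'$
values of $\mu$. Altogether, $\E\Sigma\le C\ell^{3-\kappa/4}$.

The pairs of points at distances between $5\ell_k$ and $100Y\ell_k$ are
covered by $C(L/\ell_k)^3$ such products $B^-\times B'^-$. These ranges
include all distances above $5\ell_0$. Summing over $k$, the expression under
the limits in (\ref{loc}) is at most $CR^{-\kappa/4}$. So
Theorem~\ref{poisson} applies.

\emph{Step 4: the tails are populated.}
Given the other particles, the density of $x_i$ is at least
$L^{-3}e^{-\beta W_i}$. With probability at least $1/2$, half of the other
particles have energy below a constant when $i$ is omitted. So for each small
$r$, with probability bounded below uniformly in $N$, particle $i$ lies at a
distance between $r$ and $2r$ from one such particle $j$. A transverse unit
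mode $u$ of this pair obeys $\|(H_N-\mu)u\|\le C$, where
$\mu=-2nc_{ij}|r_{ij}|^{-a}$ and $C$ is independent of $r$. For any given $E$
and small enough $r$, at least half of the spectral weight of $u$ lies below
$E$. These pairs are disjoint, so the number of levels below $E$ is at least
half the number of pairs. The longitudinal mode does the same for the positive
tail.
\end{proof}

\section{Conclusions}

For soft spheres in equilibrium, the level spacings are exactly Poissonian in
every localized window away from zero, however close it lies to a mobility
edge. For the $r^{-12}$ mixture, the limit of $P(s|\lambda<\lambda_{th})$ is
$e^{-s}$ for every $\lambda_{th}<-\Lambda$, at all temperatures and densities.

Two consequences concern the procedure of Ref.~\cite{cg}. First, if the
limiting statistics is Wigner-Dyson on $(\lambda_L,0)$ with a bounded DOS,
Theorem~\ref{repulsion} makes the fraction of levels below $\lambda_L$ an
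upper bound on the fraction of localized negative modes. Second, the levels
below any $\lambda_{th}$ include a Poisson component of positive weight. A
Brody distribution with positive exponent vanishes at $s=0$, so it cannot be
their limiting law.

We have not proved that extended modes exist. Our $\Lambda$ is far too large
to estimate the mobility edge, and the proof gives no rate of convergence. It
concerns the full Gibbs measure, whatever its phase, and not an ensemble
restricted to a metastable liquid. It also uses the untruncated power law:
with a cutoff, every isolated pair would contribute an exact doublet and hence
a zero spacing.

\end{document}
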